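\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{Groups Generated by Root Unipotents: arithmeticity in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

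\begin{abstract}
Let $q=\tfrac st$ be a rational number in lowest terms with $0<|q|<4$. We prove that
\[
\Gamma_q=\left\langle\begin{pmatrix}1&1\\0&1\end{pmatrix},\begin{pmatrix}1&0\\q&1\end{pmatrix}\right\rangle
\]
is the congruence subgroup $\Gamma_1^{(t)}(s)$ of $\SL(2,\Z[\frac1t])$. This was conjectured by Nyberg-Brodda for prime $t$ and by Hao in general. In particular, $\Gamma_q$ is not free, which settles the problem of Lyndon and Ullman.

We deduce that a finitely generated subgroup of $\SL(2,\Q)$ is $S$-arithmetic whenever it is dense in $\SL(2,\R)$ and contains a nontrivial unipotent. We also extend Hao's arithmeticity theorem for groups generated by rational elementary matrices from $n\geq3$ to $n=2$, in the optimal range of parameters.
\end{abstract}

\maketitle

\section{Introduction}
A basic question about linear groups asks when finitely many unipotent matrices generate an arithmetic group. For $i\neq j$, write $E_{ij}(x)=I_n+xe_{ij}$. Given nonzero rational numbers $Q=(q_{ij})_{i\neq j}$, put
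\[
\Gamma(Q)=\langle E_{ij}(q_{ij}):i\neq j\rangle\leq\SL(n,\Q).
\]
Building on work of Tits and Venkataramana, Hao \cite{Hao} proved that $\Gamma(Q)$ is always $S$-arithmetic when $n\geq3$. Here a subgroup of $\SL(n,\Q)$ is called \textbf{$S$-arithmetic} if it is commensurable with $\SL(n,\Z[\frac1N])$ for some $N\geq1$.

This paper treats the remaining case $n=2$. A diagonal matrix then conjugates $\Gamma(Q)$ to
\[
\Gamma_q=\langle A,B_q\rangle,\qquad A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad B_q=\begin{pmatrix}1&0\\q&1\end{pmatrix},\qquad q=q_{12}q_{21}.
\]
For $|q|\geq4$ this group is discrete and free \cite{Bre}. Whether it can be free for a rational $q$ with $0<|q|<4$ is a problem going back to Lyndon and Ullman \cite{LU}; see also Merzlyakov's Problem 15.83 in \cite{Kou}. Kim and Koberda \cite{KK} conjectured that it cannot. Write $q=\frac st$ in lowest terms, with $t\geq1$. Non-freeness was proved for $|s|\leq16$ in \cite{Far}, and for $|s|\leq27$, $|s|\neq24$, in \cite{KK}. Further special families are described in \cite{JY}. According to that account, it was not known whether non-free rational parameters accumulate at $4$.

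Both generators lie in the congruence subgroup
\[
\Gamma_1^{(t)}(s)=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL\left(2,\Z\left[\tfrac1t\right]\right):\ a-1,\ d-1,\ c\in s\Z\left[\tfrac1t\right]\right\}.
\]
The following stronger conjecture was made by Nyberg-Brodda \cite{NB} for prime $t$, and is stated in general in \cite{Hao}.

\begin{conjecture}\label{conj}
If $0<|q|<4$, then $\Gamma_q=\Gamma_1^{(t)}(s)$.
\end{conjecture}

Brody, Fisher, Mj and van Limbeek \cite{BFML} derived the $S$-arithmeticity of $\Gamma_q$ from the unproved Greenberg--Shalom hypothesis. Unconditional cases were obtained in \cite{DFH,NB}. Hao \cite{Hao} showed that, for $q\neq\pm3$, the conjectured equality holds exactly when $\Gamma_q$ contains an upper-triangular matrix outside $\langle A\rangle$. That criterion is verified in \cite{Hao} for $|s|\leq21$, for $t\equiv\pm1\pmod s$, and for families coming from quadratic Diophantine equations.

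Our main result is the full conjecture.

\begin{mthm}\label{thm:main}
For every rational number $q=\frac st$ in lowest terms with $0<|q|<4$,
\[
\Gamma_q=\Gamma_1^{(t)}(s).
\]
\end{mthm}

\begin{corollary}\label{cor:free}
For $q\in\Q\setminus\{0\}$, the group $\Gamma_q$ is free if and only if $|q|\geq4$.
\end{corollary}

Together with Hao's theorem, Theorem~\ref{thm:main} decides the arithmeticity of $\Gamma(Q)$ in every dimension.

\begin{corollary}\label{cor:all}
Let $n\geq2$ and let $Q$ be a collection of nonzero rational numbers. Then $\Gamma(Q)$ fails to be $S$-arithmetic if and only if $n=2$ and $|q_{12}q_{21}|>4$.
\end{corollary}

In fact a single unipotent suffices, provided that the group is dense.

\begin{mthm}\label{thm:dense}
Let $\Delta\leq\SL(2,\Q)$ be finitely generated and dense in $\SL(2,\R)$. Then $\Delta$ is $S$-arithmetic if and only if it contains a nontrivial unipotent element.
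\end{mthm}

Let us describe the proof of Theorem~\ref{thm:main}. It is a counting argument, and it exhibits no explicit relation. The main task is to show that $\Lambda=\Gamma_q\cap\SL(2,\Z)$ has finite index in $\SL(2,\Z)$. We compare two growth rates. One is the critical exponent $\delta$ of $\Lambda$, which exceeds $\frac12$ because $\Lambda$ contains a parabolic element. The other, $\alpha$, counts elements of bounded real norm according to their denominators. It is positive because $\Gamma_q$ is not discrete when $q\notin\Z$.

Take the roughly $e^{\delta R}$ points of a $\Lambda$-orbit in a hyperbolic disc of area about $e^R$, and move them by many elements of bounded real norm. The Cauchy--Schwarz inequality forces many near-coincidences among the resulting points, and each near-coincidence gives a new element of bounded real norm. This produces about $e^{(2\delta-1)R}$ times more expressions than there are elements, so the expressions must repeat. In Step~1 we show that the necessary amount of repetition is impossible if $\delta<1$. The tools are a heat kernel estimate and the Hochman--Solomyak theorem on Furstenberg measures. In Step~2 we combine the same count with $\delta=1$ and Selberg's $\frac3{16}$ theorem to obtain finite index. Step~3 identifies the group by the congruence subgroup property, as in \cite{DFH,Hao}.

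Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:count} contains the counting argument. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and its consequences in Section~\ref{sec:cons}.

\section{Preliminaries}\label{sec:prelim}
Let $G=\SL(2,\R)$ act on the upper half-plane $\HH$, with base point $z_0=i$. Put
\[
\tau(g)=d(z_0,gz_0)=2\log\|g\|,
\]
and let $D(R)$ be the closed disc of radius $R$ about $z_0$. We write $X\ll Y$ or $Y\gg X$ for $X=O(Y)$.

\subsection{Critical exponents and spectra}
The \textbf{critical exponent} of a discrete subgroup $\Lambda\leq G$ is
\[
\delta=\limsup_{R\to\infty}\tfrac1R\log|\{\lambda\in\Lambda:\tau(\lambda)\leq R\}|\leq1.
\]
Finite generation is not assumed in the next statement.

\begin{theorem}[Beardon \cite{Bea}; Elstrodt, Patterson and Sullivan \cite{Sul}]\label{thm:exponent}
Let $\Lambda\leq G$ be a torsion-free, nonelementary discrete subgroup containing a parabolic element. Then $\delta>\frac12$, and the bottom of the $L^2$-spectrum of the Laplacian on $\Lambda\backslash\HH$ is $\delta(1-\delta)$.
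\end{theorem}

By \cite{DM}, the heat kernel of $\HH$ at time $\sigma>0$ and distance $r\geq0$ satisfies
\begin{equation}\label{eq:heat}
\mathsf h_\sigma(r)\asymp\frac{1+r}{\sigma\sqrt{1+r+\sigma}}\exp\left(-\frac\sigma4-\frac r2-\frac{r^2}{4\sigma}\right).
\end{equation}

\begin{theorem}[Selberg \cite{Sel}]\label{thm:selberg}
For every $M\geq1$, the spectrum of the Laplacian on the orthogonal complement of the constants in $L^2(\Gamma_0(M)\backslash\HH)$ is contained in $[\frac3{16},\infty)$.
\end{theorem}

\begin{theorem}[Howe--Moore \cite{HM}]\label{thm:HM}
If a unitary representation of $\SL(2,\Q_p)$ has no nonzero invariant vector, then its matrix coefficients vanish at infinity.
\end{theorem}

\subsection{Furstenberg measures}
We need a special case of \cite[Theorem 1.1]{HS}. The Diophantine hypothesis made there is automatic for rational matrices. We write $P^k$ for the set of products of $k$ elements of $P$.

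\begin{theorem}[Hochman--Solomyak]\label{thm:HS}
Let $P\subset\SL(2,\Q)$ be a finite set with $|P^k|=|P|^k$ for all $k$. Suppose that $\langle P\rangle$ is unbounded in $G$ and preserves no nonempty finite subset of $\partial\HH$. Let $w_1,w_2,\ldots$ be independent and uniform in $P$, let $\nu$ be the stationary measure on $\partial\HH$, and let $\chi$ be the almost sure limit of $\frac1k\tau(w_1\cdots w_k)$. Then, for $\nu$-almost every $\xi$, the arc $I(\xi,\rho)$ of radius $\rho$ about $\xi$ satisfies
\[
\lim_{\rho\to0}\frac{\log\nu(I(\xi,\rho))}{\log\rho}=\min\left\{1,\frac{\log|P|}{\chi}\right\}.
\]
\end{theorem}

\subsection{Arithmeticity and congruence subgroups}
The next lemma is due to Venkataramana; see \cite{LZ}. We include the short proof.

\begin{lemma}\label{lem:venky}
Let $\Delta\leq\SL(2,\Z[\frac1N])$ contain a finite-index subgroup of $\SL(2,\Z)$. Let $N'$ be the product of the primes $p$ for which $\Delta$ is unbounded in $G_p=\SL(2,\Q_p)$. Then $\Delta$ is commensurable with $\SL(2,\Z[\frac1{N'}])$.
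\end{lemma}

\begin{proof}
The closure $\overline\Delta$ of $\Delta$ in $\prod_{p\mid N}G_p$ is open. For $p\mid N'$, its projection to $G_p$ is open and noncompact, so it equals $G_p$. Then $\overline\Delta\cap G_p$ is open and normal in $G_p$, so it too equals $G_p$. Hence $\overline\Delta$ is the product of $\prod_{p\mid N'}G_p$ and a compact open subgroup of the other factors. It follows that $\Delta'=\overline\Delta\cap\SL(2,\Z[\frac1N])$ is commensurable with $\SL(2,\Z[\frac1{N'}])$. By density, $\Delta'=\Delta\cdot(\Delta'\cap\SL(2,\Z))$, so $[\Delta':\Delta]<\infty$.
\end{proof}

\begin{theorem}[Serre \cite{Ser}]\label{thm:CSP}
For $t\geq2$, every finite-index subgroup of $\SL(2,\Z[\frac1t])$ contains the kernel of reduction modulo some positive integer coprime to $t$.
\end{theorem}

\section{Counting elements of bounded real norm}\label{sec:count}
In this section, and in Steps 1 and 2 of the next, we fix $q=\frac st\in(0,4)$ with $s\geq5$. Thus $t\geq2$. All constants may depend on $q$.

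\subsection{The setting}
Let $\Lambda=\Gamma_q\cap\SL(2,\Z)$, and let $\delta$ be its critical exponent. The group $\Lambda$ contains $A$ and $B_s=B_q^t$. It is therefore nonelementary and Zariski dense, and it surjects onto $\SL(2,\Z/M\Z)$ for every $M$ coprime to $s$. All its traces are congruent to $2$ modulo $s$, so it is torsion-free and its parabolic elements are unipotent. By Theorem~\ref{thm:exponent}, $\delta>\frac12$.

The trace $2-q$ of $A^{-1}B_q$ lies in $(-2,2)$ and is not an algebraic integer. This element is thus elliptic of infinite order, and $\Gamma_q$ is not discrete in $G$. Adapting a device from \cite{BFML}, choose a set $S$ of primes dividing $t$ which is minimal subject to the condition that
\[
\Gamma=\Gamma_q\cap\SL\left(2,\Z\left[\tfrac1p:p\in S\right]\right)
\]
is not discrete in $G$. Then $S\neq\emptyset$. The Lie algebra of the closure of $\Gamma$ is nonzero and $\Lambda$-invariant, so $\Gamma$ is dense in $G$.

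For $p\in S$, let $T_p$ be the Bruhat--Tits tree of $\SL(2,\Q_p)$, and let $o_p$ be the vertex fixed by $\SL(2,\Z_p)$. The stabilizer in $\Gamma$ of $o=(o_p)_{p\in S}$ is $\Lambda$. For $g\in\Gamma$ and $m\in\Z_{\geq0}^S$, put
\[
\kappa(g)=\bigl(d(o_p,go_p)\bigr)_{p\in S},\qquad\|m\|=\sum_{p\in S}m_p\log p,\qquad\ell(g)=\|\kappa(g)\|.
\]
The coordinates of $\kappa(g)$ are even, and $e^{\ell(g)/2}$ is the common denominator of the entries of $g$. Both $\tau$ and $\ell$ are subadditive. Moreover, $\kappa$ is unchanged by inversion and by multiplication by $\Lambda$ on either side.

\begin{lemma}\label{lem:finite}
Let $r>0$. For $p\in S$, a vertex $x$ of $T_p$ and a point $z\in\HH$, the number of $g\in\Gamma$ with $go_p=x$ and $d(gz_0,z)\leq r$ is bounded in terms of $r$ alone.
\end{lemma}

\begin{proof}
For two such elements $g,g'$, the element $g^{-1}g'$ lies in $\Gamma\cap\SL(2,\Z_p)$ and has $\tau\leq2r$. By the minimality of $S$, this subgroup is discrete in $G$.
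\end{proof}

Let $\ini(g)$ be the tuple of initial edges of the segments $[o_p,go_p]$, with an empty entry when $go_p=o_p$. It takes finitely many values. We call a product $g\cdot h$ \textbf{reduced} if $\ini(g^{-1})$ and $\ini(h)$ have no edge in common. In that case $go_p\in[o_p,gho_p]$ for every $p$, and hence
\begin{equation}\label{eq:reduced}
\text{$go$ is determined by $gh$ and $\kappa(g)$.}
\end{equation}
Fix a finite set $F\subset\Lambda$ which surjects onto $\prod_{p\in S}\SL(2,\Z/p\Z)$. For any $g,h\in\Gamma$ there is an $f\in F$, depending only on $\ini(g^{-1})$ and $\ini(h)$, such that $gf\cdot h$ is reduced. Equivalently, $g\cdot fh$ is reduced.

\subsection{The growth rate}
Define
\[
\cN(n,r)=|\{g\in\Gamma:\ell(g)\leq n,\ \tau(g)\leq r\}|.
\]

\begin{lemma}\label{lem:growth}
There is an $\alpha\in(0,1]$ for which the following hold as $n\to\infty$.
\begin{enumerate}
\item For each fixed $r$, we have $\cN(n,r)\leq e^{\alpha n+o(n)}$.
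\item There are sets $\cE_n\subset\Gamma$ with $|\cE_n|=e^{\alpha n+o(n)}$, on each of which $\tau\leq1$, $\ell\leq n$ and $\kappa$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:finite}, applied to any one prime, gives $\cN(n,1)\ll e^n$. Put
\[
\alpha=\limsup_{n\to\infty}\tfrac1n\log\cN(n,1).
\]
Since $\Gamma$ is dense, finitely many left $\Gamma$-translates of $\{\tau<1\}$ cover the compact set $\{\tau\leq r\}\subset G$. Therefore
\begin{equation}\label{eq:radius}
\cN(n,r)\leq C_r\,\cN(n+C_r,1)
\end{equation}
for some constant $C_r$. This proves (1).

Let $\cE\subset\Gamma$ be any nonempty set on which $\tau\leq1$ and $\kappa$ has a constant value $m$. Given $g\in\cE$ and an element $h$ counted by $\cN(n,1)$, form a reduced product $gf\cdot h$ with $f\in F$. By \eqref{eq:reduced} and Lemma~\ref{lem:finite}, each product arises from boundedly many pairs $(g,h)$. Using \eqref{eq:radius}, we obtain
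\[
|\cE|\,\cN(n,1)\leq C\,\cN(n+\|m\|+C,1),
\]
with $C$ independent of $\cE$ and $n$. Iteration and monotonicity give
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}\tfrac1n\log\cN(n,1)\geq\frac{\log(|\cE|/C)}{\|m\|+C}.
\end{equation}

Fix an integer $J>C$, and choose $g\in\Gamma$ which is not upper triangular and is very close to the identity in $G$. The elements $A^jgA^{-j}$, $1\leq j\leq J$, are distinct, have $\tau\leq1$, and have the same value of $\kappa$. So \eqref{eq:liminf} shows that $\alpha>0$.

Finally, let $\cE_n$ be a largest fibre of $\kappa$ in the set counted by $\cN(n,1)$. Then $|\cE_n|\gg n^{-|S|}\cN(n,1)$. Apply \eqref{eq:liminf} to these sets along a sequence realizing the upper limit $\alpha$. It follows that the lower limit is also $\alpha$, which proves (2).
\end{proof}

\subsection{Near-coincidences}
The following proposition is the central point of the paper. Here and in its corollary, $R$ tends to infinity along a sequence, and the data $W,l,m,\mu$ depend on $R$.

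\begin{proposition}\label{prop:overlap}
There is a constant $r_0$ with the following property. Let $W\subset\Gamma$ be nonempty finite sets on which $\tau\leq R$. For large $R$ there is an $l\in\Z_{\geq0}^S$, with $\min_pl_p\geq\log R$ and $\|l\|\leq4R/\alpha$, for which at least
\[
|W|^2e^{\alpha\|l\|-R-o(R)}
\]
triples $(w,g,w')\in W\times\Gamma\times W$ satisfy
\begin{equation}\label{eq:triples}
\kappa(g)=l,\qquad\tau(g)\leq r_0,\qquad\tau(w^{-1}gw')\leq1,
\end{equation}
and have both $w^{-1}\cdot g$ and $g\cdot w'$ reduced.
\end{proposition}

\begin{proof}
Put $r_0=2+2\max_F\tau$ and $n=2R/\alpha$. At the cost of a constant factor, we may assume that $\ini(w)$ is constant on $W$. Pass likewise to a subset of $\cE_n$ on which $\ini(h^{-1})$ is constant, and multiply it on the right by a suitable element of $F$. We obtain a set $\cE$ with
\[
|\cE|=e^{\alpha n+o(R)}=e^{2R+o(R)}
\]
such that $h\cdot w$ is reduced for all $h\in\cE$ and $w\in W$. On $\cE$ we have $\tau\leq r_0/2$, and $\kappa$ has a constant value $m$ with $\|m\|\leq n$.

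The points $hwz_0$ lie in $D(R+r_0)$, which can be partitioned into $O(e^R)$ sets of diameter at most $1$. By the Cauchy--Schwarz inequality, there are $\gg|\cE|^2|W|^2e^{-R}$ quadruples $(h,h',w,w')\in\cE\times\cE\times W\times W$ with $d(hwz_0,h'w'z_0)\leq1$. For each of them, $g=h^{-1}h'$ satisfies
\[
\tau(g)\leq r_0,\qquad\ell(g)\leq2n,\qquad\tau(w^{-1}gw')\leq1.
\]

By Lemma~\ref{lem:finite}, only $R^{O(1)}$ elements $g$ have $\tau(g)\leq r_0$ and some coordinate of $\kappa(g)$ less than $\log R$. They account for at most $R^{O(1)}|\cE||W|^2$ quadruples. This is a negligible proportion, and we discard them. There are $R^{O(1)}$ possible values of $\kappa(g)$. So some value $l$, obeying the stated bounds, occurs for at least
\begin{equation}\label{eq:quad}
|W|^2e^{2\alpha n-R-o(R)}
\end{equation}
quadruples.

Fix $g$ with $\kappa(g)=l$, and suppose that $g=h^{-1}h'$ with $h,h'\in\cE$. In the tree $T_p$, the vertex $h^{-1}o_p$ is at distance $m_p$ from both $o_p$ and $go_p$. Its projection to $[o_p,go_p]$ is therefore the midpoint, and its distance from the midpoint is $m_p-l_p/2$. This has two consequences.

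First, $\ini(g)=\ini(h^{-1})$, since every $l_p$ is positive. By symmetry, $\ini(g^{-1})=\ini(h'^{-1})$. Hence $w^{-1}\cdot g$ and $g\cdot w'$ are reduced.

Second, if $g=h_1^{-1}h_1'$ is another representation, then $d(h^{-1}o_p,h_1^{-1}o_p)\leq2m_p-l_p$ for all $p$. Thus $\ell(hh_1^{-1})\leq2n-\|l\|$, while $\tau(hh_1^{-1})\leq r_0$. The number of representations of $g$ is consequently at most
\[
\cN(2n-\|l\|,r_0)\leq e^{2\alpha n-\alpha\|l\|+o(R)}.
\]
Dividing \eqref{eq:quad} by this bound gives the proposition.
\end{proof}

\begin{corollary}\label{cor:mult}
Let $W$ be as in Proposition~\ref{prop:overlap}. Suppose that $\kappa$ has a constant value $m$ on $W$, with $\|m\|=O(R)$, and that each coset $\Lambda w$ contains at most $\mu$ elements of $W$. Then
\[
|W|^2\leq\mu\,e^{R+2\alpha\|m\|+o(R)}.
\]
\end{corollary}

\begin{proof}
Send each triple from Proposition~\ref{prop:overlap} to $\gamma=w^{-1}gw'$. The number of possible images is at most
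\[
\cN(2\|m\|+\|l\|,1)\leq e^{2\alpha\|m\|+\alpha\|l\|+o(R)}.
\]
Since every $l_p$ is positive, $\ini(gw')=\ini(g)$, and so $w^{-1}\cdot gw'$ is reduced. By \eqref{eq:reduced}, $\gamma$ determines $w^{-1}o$, that is, the coset $\Lambda w$. This leaves at most $\mu$ choices for $w$. Once $w$ is chosen, the reduced product $g\cdot w'=w\gamma$ determines $go$. By Lemma~\ref{lem:finite} there are then $O(1)$ choices for $g$, and each determines $w'$. Thus every $\gamma$ has $O(\mu)$ preimages, and the inequality follows.
\end{proof}

\subsection{Free subsemigroups}
We shall apply these estimates to product sets $W=P^k$. Suitable sets $P$ come from a standard ping-pong construction; compare \cite{Qui} for such arguments in the study of growth.

\begin{lemma}\label{lem:schottky}
Let $L\to\infty$ along a sequence, and let $V_L\subset\Gamma$ be nonempty finite sets on which $|\tau-L|\leq2$ and $\kappa$ has a constant value $m_L$. Along a subsequence, there are an element $f\in\Lambda$ and a constant $C_0$, both independent of $L$, and sets $P_L\subset fV_L$ with $|P_L|\gg|V_L|/L^2$, with the following properties. For all $k\geq1$ and all $w=w_1\cdots w_k$ with $w_j\in P_L$:
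\begin{enumerate}
\item[(a)] $\kappa(w)=km_L$ and $|\tau(w)-kL|\leq C_0k$;
\item[(b)] each point $w_1\cdots w_jz_0$, $0\leq j\leq k$, is within $C_0$ of $[z_0,wz_0]$;
\item[(c)] $w$ determines the $k$-tuple $(w_1,\ldots,w_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the circle of directions at $z_0$ into $\lceil L\rceil$ equal arcs. Sort the elements $v\in V_L$ by $\ini(v)$, by $\ini(v^{-1})$, and by the arcs containing the directions of $vz_0$ and $v^{-1}z_0$. Let $V_L'$ be a largest class. Along a subsequence, the two tuples of edges do not depend on $L$, and $v^{\pm1}z_0\to\xi^\pm\in\partial\HH$ uniformly for $v\in V_L'$.

The elements $f\in\Lambda$ for which $v\cdot fv'$ is reduced for all $v,v'\in V_L'$ include a coset of a finite-index subgroup. That subgroup is nonelementary and does not fix $\xi^+$. So we can choose such an $f$ with $f\xi^+\neq\xi^-$.

Let $w_1,\ldots,w_k\in fV_L'$. In each tree the path through the vertices $w_1\cdots w_jo_p$ is constant or has no backtracking, so $\kappa(w)=km_L$. In $\HH$ the broken geodesic through the points $w_1\cdots w_jz_0$ has sides of length $L+O(1)$. For large $L$ its angles are bounded below by a fixed positive number, because $f\xi^+\neq\xi^-$. By the local-to-global property of hyperbolic space, for large $L$ its vertices are within $O(1)$ of $[z_0,wz_0]$, and its length exceeds $\tau(w)$ by $O(k)$. The constants depend only on the angle bound. This gives (a) and (b).

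It follows that $w$ determines $w_1o$ exactly, and $w_1z_0$ up to a distance $C$ independent of $L$ and $k$. By Lemma~\ref{lem:finite}, there is a subset $P_L\subset fV_L'$ with $|P_L|\gg|V_L'|$ in which no two distinct elements $v,v'$ have both $vo=v'o$ and $d(vz_0,v'z_0)\leq C$. For this subset, (c) follows by induction on $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We keep the notation of Section~\ref{sec:count} for the first two steps. By the definition of $\delta$, there is a sequence of integers $L\to\infty$ along which
\begin{equation}\label{eq:annulus}
\Lambda_L=\{\lambda\in\Lambda:L-1<\tau(\lambda)\leq L\}\quad\text{satisfies}\quad|\Lambda_L|=e^{\delta L+o(L)}.
\end{equation}

\subsection{Step 1: the critical exponent is one}
For $z\in\HH$, put
\[
\mu_R(z)=|\{\lambda\in\Lambda:\lambda z\in D(R)\}|.
\]
This function bounds the multiplicity in Corollary~\ref{cor:mult}. We first show that, if $\delta<1$, it is usually much smaller than $e^{(2\delta-1)R}$. The estimate is a large-deviation version of Ledrappier's inequality between entropy and the bottom of the spectrum \cite{Led}.

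\begin{lemma}\label{lem:heat}
Suppose that $\delta<1$. There is a $c\in(0,1)$ such that, for all large $R$, the set
\[
Z_R=\{z\in D(R):\mu_R(z)\geq e^{(2\delta-1-c)R}\}
\]
can be covered by at most $e^{(1-c)R}$ discs of radius $1$.
\end{lemma}

\begin{proof}
Let $X=\Lambda\backslash\HH$ and $\omega=\delta(1-\delta)>0$. Since $\delta>\frac12$, we can fix $b$ with $1<b<2\delta$. Then
\[
\beta:=1-\frac{4\omega}b<2\delta-1.
\]
The function $\mu_1$ descends to a bounded, compactly supported function on $X$. Its evolution under the heat flow is
\[
u_\sigma(z)=\sum_{\lambda\in\Lambda}\int_{D(1)}\mathsf h_\sigma(d(\lambda z,y))\,dy.
\]
By Theorem~\ref{thm:exponent}, the usual Stroock--Varopoulos computation gives
\[
\frac d{d\sigma}\int_Xu_\sigma^b=-\frac{4(b-1)}b\int_X|\nabla u_\sigma^{b/2}|^2\leq-\frac{4(b-1)\omega}b\int_Xu_\sigma^b,
\]
and hence
\[
\int_Xu_\sigma^b\ll e^{-4(b-1)\omega\sigma/b}.
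\]
To justify the integration by parts, one applies the computation to the Dirichlet heat flow on smooth compact domains exhausting $X$. The last bound then passes to the limit by monotone convergence.

By \eqref{eq:heat}, $\mathsf h_R(r)\gg R^{-3/2}e^{-R}$ for $r\leq R+1$. So $\mu_R\ll R^{3/2}e^Ru_R$, and unfolding gives
\begin{equation}\label{eq:moment}
\int_{D(R)}\mu_R^{b-1}=\int_X\mu_R^b\ll R^3e^{bR-4(b-1)\omega R/b}=R^3e^{R+(b-1)\beta R}.
\end{equation}

Take a maximal $1$-separated subset of $Z_R$. The unit discs about its points cover $Z_R$. The open discs of radius $\frac12$ about its points are disjoint and lie in $D(R+1)$, and on them $\mu_{R+1}\geq e^{(2\delta-1-c)R}$. By \eqref{eq:moment} for $R+1$, the number of points is
\[
\ll R^3e^{R-(b-1)(2\delta-1-\beta-c)R}.
\]
It suffices to choose $c$ so small that $(b-1)(2\delta-1-\beta-c)>c$.
\end{proof}

\begin{proposition}\label{prop:delta}
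We have $\delta=1$.
\end{proposition}

\begin{proof}
Suppose that $\delta<1$, and let $c$ be as in Lemma~\ref{lem:heat}. Put $V_L=\cE_{L/\alpha}\Lambda_L$. Since $h\lambda o=ho$, Lemma~\ref{lem:finite} shows that each element of $V_L$ has boundedly many factorizations $h\lambda$. Apply Lemma~\ref{lem:schottky} to these sets. We obtain $P=P_L$ and $m=m_L$ with
\begin{equation}\label{eq:P}
\log|P|=(1+\delta)L+o(L),\qquad\alpha\|m\|\leq L.
\end{equation}

We claim that Theorem~\ref{thm:HS} applies to $P$ for large $L$. By (c), $|P^k|=|P|^k$. By (a), every element of $P$ is hyperbolic. So if $\langle P\rangle$ preserved a nonempty finite subset of $\partial\HH$, all elements of $P$ would fix a common point $\eta$. For a given $h$, the elements $\lambda\in\Lambda$ with $fh\lambda\eta=\eta$ lie in one coset $\lambda_0\langle u\rangle$ of the cyclic group $\operatorname{Stab}_\Lambda(\eta)$. Such a coset contains $O(e^{L/2})$ elements with $\tau\leq L$. Indeed, for hyperbolic $u$ it contains $O(L)$ of them, since translation lengths in $\SL(2,\Z)$ are bounded below. For unipotent $u\neq I$, the matrices $\lambda_0u^j=\lambda_0+j\lambda_0(u-I)$ form a nonconstant arithmetic progression of integer matrices, and we count those of norm at most $e^{L/2}$. Summing over $h$ would give $\log|P|\leq\frac32L+o(L)$. This contradicts \eqref{eq:P} and proves the claim.

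Put $\varepsilon=c/3$. Fix $L$ so large that the claim holds and
\[
\log|P|>L+C_0,\qquad L-C_0\geq(1-\varepsilon)(L+C_0).
\]
Since $\chi\leq L+C_0$, the stationary measure $\nu$ has local dimension $1$ almost everywhere. By Egorov's theorem there is a set $\Omega\subset\partial\HH$ with $\nu(\Omega)\geq\frac12$ such that
\[
\nu(\Omega\cap I)\ll\operatorname{length}(I)^{1-\varepsilon}\qquad\text{for all arcs }I.
\]
Here and in the next paragraph the implied constants may depend on $L$.

Let $w_1,w_2,\ldots$ be independent and uniform in $P$. The points $w_1\cdots w_kz_0$ converge to a point $\xi\in\partial\HH$ with law $\nu$, and by (b) they stay within $C_0$ of the ray $[z_0,\xi)$. Put $R=k(L+C_0)$ and $w=w_1\cdots w_k$. By (a),
\[
(1-\varepsilon)R\leq\tau(w)\leq R.
\]
So the event that $wz_0$ lies in a given unit disc forces $\xi$ into a fixed arc of length $O(e^{-(1-\varepsilon)R})$. Lemma~\ref{lem:heat} now gives
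\[
\operatorname{Prob}(wz_0\in Z_R,\ \xi\in\Omega)\ll e^{(1-c)R}e^{-(1-\varepsilon)^2R}\leq e^{-cR/3}.
\]
By (c), $w$ is uniform in $P^k$. Therefore, for large $k$, the set
\[
W=\{w\in P^k:wz_0\notin Z_R\}
\]
has at least $\frac13|P|^k$ elements.

If $w$ and $\lambda w$ both lie in $W$, with $\lambda\in\Lambda$, then $\lambda wz_0\in D(R)$. Thus $\Lambda w$ contains at most $\mu_R(wz_0)<e^{(2\delta-1-c)R}$ elements of $W$. Corollary~\ref{cor:mult} yields
\[
\tfrac19|P|^{2k}\leq e^{(2\delta-c)R+2\alpha k\|m\|+o(R)}.
\]
Take logarithms, divide by $k$, and let $k\to\infty$. We get
\[
2\log|P|\leq(2\delta-c)(L+C_0)+2L.
\]
This holds for all large $L$ in our sequence, with $c$ and $C_0$ independent of $L$. By \eqref{eq:P}, it implies $2+2\delta\leq2+2\delta-c$, a contradiction.
\end{proof}

\subsection{Step 2: finite index}
For $l\in\Z_{\geq0}^S$, let $\Sigma_l$ be the set of tuples of vertices $(x_p)_{p\in S}$ with $d(o_p,x_p)=l_p$. As an $\SL(2,\Z)$-set, it is $\mathbb P^1(\Z/M\Z)$, where $M=\prod_pp^{l_p}$. We use Selberg's theorem in the following form.

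\begin{lemma}\label{lem:expansion}
Let $Y\subset\Sigma_l$ and $L\geq1$. The matrix
\[
K_L(x,y)=|\{\lambda\in\SL(2,\Z):\tau(\lambda)\leq L,\ \lambda x=y\}|,\qquad x,y\in Y,
\]
has operator norm $O\bigl(e^{3L/4}+e^L|Y|/|\Sigma_l|\bigr)$ on $\ell^2(Y)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
The quotient of $\HH\times\Sigma_l$ by $\PSL(2,\Z)$ is $\Gamma_0(M)\backslash\HH$, which has area $\frac\pi3|\Sigma_l|$. For a nonnegative function $\phi$ supported on $Y$, let $\widetilde\phi$ be the function on this quotient obtained by summing the translates of $1_{D(1)}\otimes\phi$. The translates of $D(1)$ have bounded overlap, so
\[
\|\widetilde\phi\|_2\ll\|\phi\|_2,\qquad\int\widetilde\phi\ll\|\phi\|_1\leq|Y|^{1/2}\|\phi\|_2.
\]
Let $\mathcal K$ be the operator which integrates over discs of radius $L+2$ in the variable of $\HH$. If $\tau(\lambda)\leq L$ and $z\in D(1)$, then $\lambda^{-1}D(1)$ lies in the disc of radius $L+2$ about $z$. Unfolding therefore gives, for $\phi,\psi\geq0$,
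\[
\sum_{x,y}K_L(x,y)\phi(x)\psi(y)\ll\langle\widetilde\phi,\mathcal K\widetilde\psi\rangle.
\]
The operator $\mathcal K$ is a function of the Laplacian. Its value at the spectral point $\zeta(1-\zeta)$ is $\int_{D(L+2)}(\operatorname{Im}z)^\zeta$. On the constants it is $O(e^L)$. On their orthogonal complement we may take $\frac12\leq\operatorname{Re}\zeta\leq\frac34$ by Theorem~\ref{thm:selberg}, and the value is $O(e^{3L/4})$. Hence
\[
\langle\widetilde\phi,\mathcal K\widetilde\psi\rangle\ll\left(e^L\frac{|Y|}{|\Sigma_l|}+e^{3L/4}\right)\|\phi\|_2\|\psi\|_2.
\]
Since $K_L$ has nonnegative entries, this bounds its norm.
\end{proof}

\begin{proposition}\label{prop:index}
The group $\Lambda$ has finite index in $\SL(2,\Z)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:schottky} to $V_L=\Lambda_L$. By \eqref{eq:annulus} and Proposition~\ref{prop:delta}, we obtain $P=P_L\subset\Lambda$ with $\log|P|=L+o(L)$. By Lemma~\ref{lem:expansion}, there is a constant $C_1$, independent of $L$, $l$ and $Y$, such that
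\begin{equation}\label{eq:small}
|Y|\leq e^{-L/4}|\Sigma_l|\quad\Longrightarrow\quad\|K_{L+C_0}\|\leq C_1e^{3L/4}.
\end{equation}
Fix $L$ so large that
\begin{equation}\label{eq:choice}
|P|^2e^{-(L+C_0)}>C_1e^{3L/4}.
\end{equation}
Now apply Proposition~\ref{prop:overlap} with $W=P^k$ and $R=k(L+C_0)$, as $k\to\infty$. It provides $l=l(k)$ and a family of triples satisfying \eqref{eq:triples}. Put
\[
r=L+3C_0+r_0,\qquad Y=\{go:g\in\Gamma,\ \kappa(g)=l,\ \tau(g)\leq r\}\subset\Sigma_l.
\]
The number $r$ does not depend on $k$, so $|Y|\leq e^{\alpha\|l\|+o(R)}$ by Lemma~\ref{lem:growth}. We shall show that $Y$ has density bounded below in $\Sigma_l$.

Let $(w,g,w')$ be one of the triples, with $w=w_1\cdots w_k$ and $w'=w_1'\cdots w_k'$. Corresponding endpoints of $[z_0,wz_0]$ and $[gz_0,gw'z_0]$ are at distance at most $r_0$. By (b) and convexity, each $w_1\cdots w_jz_0$ is within $C_0+r_0$ of the second segment. By (a) and (b), each point of that segment is within $L+2C_0$ of some $gw_1'\cdots w_{j'}'z_0$. So for every $j$ there is a $j'$ such that
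\[
g_j=(w_1\cdots w_j)^{-1}g\,w_1'\cdots w_{j'}'
\]
has $\tau(g_j)\leq r$. Since $P\subset\Lambda$, we have $\kappa(g_j)=l$, and
\[
y_j:=(w_1\cdots w_j)^{-1}go=g_jo\in Y\qquad(0\leq j\leq k).
\]

The data $(y_0,w_1,\ldots,w_k)$ determine the triple up to $O(1)$ choices. Indeed, Lemma~\ref{lem:finite} applies first to $g$, and then to $w'\in\Lambda$, because $d(w'z_0,g^{-1}wz_0)\leq1$. Since $y_j=w_j^{-1}y_{j-1}$, the number of such data is at most $\langle K_{L+C_0}^k1_Y,1_Y\rangle$. Therefore
\[
|P|^{2k}e^{\alpha\|l\|-R-o(R)}\ll\|K_{L+C_0}\|^k|Y|\leq\|K_{L+C_0}\|^ke^{\alpha\|l\|+o(R)}.
\]
Take $k$-th roots and compare with \eqref{eq:small} and \eqref{eq:choice}. We conclude that
\begin{equation}\label{eq:density}
|Y|>e^{-L/4}|\Sigma_l|\qquad\text{for all large }k.
\end{equation}

By Lemma~\ref{lem:finite}, $|Y|\ll p^{l_p}$ for each $p\in S$, uniformly in $k$. On the other hand, $|\Sigma_l|\geq\prod_{p\in S}p^{l_p}$, and every $l_p$ tends to infinity. So \eqref{eq:density} forces $S$ to consist of a single prime $p$. We now regard $l$ as an even integer.

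The group $\SL(2,\Z[\frac1p])$, which contains $\Gamma$, is discrete in $\mathbf G=G\times\SL(2,\Q_p)$. Put
\[
U=\{\tau\leq r+1\}\times\SL(2,\Z_p),\qquad\Phi(\Gamma x)=\sum_{\gamma\in\Gamma}1_U(\gamma^{-1}x).
\]
The function $\Phi$ is bounded and compactly supported on $\Gamma\backslash\mathbf G$. Let $a_l=\operatorname{diag}(p^{l/2},p^{-l/2})\in\SL(2,\Q_p)$. Then
\[
\int_{\Gamma\backslash\mathbf G}\Phi(xa_l)\Phi(x)\,dx=\sum_{\gamma\in\Gamma}\operatorname{vol}\{x\in U:\gamma^{-1}xa_l\in U\}.
\]
If $\kappa(\gamma)=l$ and $\tau(\gamma)\leq r$, the set on the right contains every $(x_\infty,x_p)\in U$ with $\tau(x_\infty)\leq1$ and $x_pa_lo=\gamma o$. Its volume is thus $\gg1/|\Sigma_l|$. There are at least $|Y|$ such $\gamma$. By \eqref{eq:density}, this matrix coefficient stays bounded away from zero while $a_l$ tends to infinity.

By Theorem~\ref{thm:HM}, the space $L^2(\Gamma\backslash\mathbf G)$ contains a nonzero $\SL(2,\Q_p)$-invariant vector. This vector is a left $\Gamma$-invariant measurable function on $G$. Since $\Gamma$ is dense in $G$, it is constant almost everywhere. Hence $\Gamma\backslash\mathbf G$ has finite volume, and $\Gamma$ has finite index in $\SL(2,\Z[\frac1p])$. Intersecting with $\SL(2,\Z)$ proves the proposition.
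\end{proof}

\subsection{Step 3: the group structure}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $\Gamma_{-q}=\Gamma_q$, we may take $q>0$. For $1\leq s\leq4$, it is classical that $\langle A,B_s\rangle=\Gamma_1(s)$. This settles the case $t=1$, so let $t\geq2$. The group $\Gamma_q$ contains a finite-index subgroup of $\SL(2,\Z)$, by the classical fact if $s\leq4$ and by Proposition~\ref{prop:index} if $s\geq5$. The trace $2-q$ is not $p$-integral for any $p\mid t$, so $\Gamma_q$ is unbounded at all these primes. By Lemma~\ref{lem:venky}, it has finite index in $\SL(2,\Z[\frac1t])$.

By Theorem~\ref{thm:CSP}, $\Gamma_q$ contains the kernel of reduction modulo some $M$ coprime to $t$. We may assume that $s\mid M$. The image $H$ of $\Gamma_q$ in $\SL(2,\Z/M\Z)$ contains $E_{12}(x)$ and $E_{21}(sx)$ for all $x\in\Z/M\Z$. It remains to show that $H$ contains every matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant one with $a\equiv1$ and $c\equiv0\pmod s$.

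By the Chinese remainder theorem, left multiplication by some $E_{12}(x)$ makes $a$ a unit, and it preserves both congruences. Then
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}=E_{21}(c/a)\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}E_{12}(b/a),
\]
and the two outer factors lie in $H$. Write $a=1+sy$. The matrix $E_{12}(y)E_{21}(s)\in H$ has first column $(a,s)$. Factoring it in the same way shows that $\operatorname{diag}(a,a^{-1})\in H$. Hence $\Gamma_q=\Gamma_1^{(t)}(s)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dense} and the corollaries}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
An $S$-arithmetic group contains a nontrivial power of $A$. Conversely, suppose that $\Delta$ contains a nontrivial unipotent. Conjugation by $\GL(2,\Q)$ preserves the hypotheses and the conclusion, so we may assume that $A\in\Delta$. By density, there is a $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Delta$ with $0<|c|<2$. Conjugation by $E_{12}(-a/c)$ fixes $A$ and takes $gAg^{-1}$ to $B_{-c^2}$. We may thus assume that $\Gamma_{-c^2}\leq\Delta$. By Theorem~\ref{thm:main}, $\Delta$ contains a finite-index subgroup of $\SL(2,\Z)$. Being finitely generated, $\Delta$ lies in some $\SL(2,\Z[\frac1N])$, and Lemma~\ref{lem:venky} applies.
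\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
For $|q|\geq4$ the group is free by \cite{Bre}. For $|q|\in\{1,2,3\}$, the element $A^{-1}B_{|q|}$ is nontrivial and has finite order. In all other cases $t\geq2$, and by Theorem~\ref{thm:main} the group $\Gamma_q$ contains the noncyclic abelian group $E_{12}(\Z[\frac1t])$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
The case $n\geq3$ is the theorem of \cite{Hao} recalled in the introduction. Let $n=2$ and $q=q_{12}q_{21}$. If $|q|<4$, apply Theorem~\ref{thm:main}. If $|q|=4$, then $\Gamma_q=\Gamma_1(4)$. If $|q|>4$, the region
\[
\{z\in\HH:|\operatorname{Re}z|<\tfrac12,\ |qz+1|>1,\ |qz-1|>1\}
\]
is a fundamental domain for $\Gamma_q$, and it has infinite area. So $\Gamma_q$ is discrete of infinite covolume in $G$, whereas an $S$-arithmetic subgroup is either a lattice or dense.
\end{proof}

\begin{thebibliography}{BFML23}

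\bibitem[Bea68]{Bea} A. F. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. (3) 18 (1968), 461--483.

\bibitem[Bre55]{Bre} J. L. Brenner, \emph{Quelques groupes libres de matrices}, C. R. Acad. Sci. Paris 241 (1955), 1689--1691.

\bibitem[BFML23]{BFML} N. Brody, D. Fisher, M. Mj and W. van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem[DM88]{DM} E. B. Davies and N. Mandouvalos, \emph{Heat kernel bounds on hyperbolic space and Kleinian groups}, Proc. London Math. Soc. (3) 57 (1988), 182--208.

\bibitem[DFH23]{DFH} A. S. Detinko, D. L. Flannery and A. Hulpke, \emph{Freeness and $S$-arithmeticity of rational M\"obius groups}, Contemp. Math. 783 (2023), 47--56.

\bibitem[Far95]{Far} S. P. Farbman, \emph{Non-free two-generator subgroups of $\SL_2(\Q)$}, Publ. Mat. 39 (1995), 379--391.

\bibitem[Hao26]{Hao} Y. Hao, \emph{Groups generated by root unipotents: higher-rank and rank-one}, arXiv preprint, July 2026.

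\bibitem[HS17]{HS} M. Hochman and B. Solomyak, \emph{On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products}, Invent. Math. 210 (2017), 815--875.

\bibitem[HM79]{HM} R. E. Howe and C. C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem[JY25]{JY} W. Jang and D. Yi, \emph{On non-freeness of groups generated by two parabolic matrices with rational parameters: limit points and the orbit test}, arXiv:2512.20524.

\bibitem[KM]{Kou} E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem[KK22]{KK} S.-h. Kim and T. Koberda, \emph{Non-freeness of groups generated by two parabolic elements with small rational parameters}, Michigan Math. J. 71 (2022), 809--833.

\bibitem[Led90]{Led} F. Ledrappier, \emph{Harmonic measures and Bowen--Margulis measures}, Israel J. Math. 71 (1990), 275--287.

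\bibitem[LZ01]{LZ} A. Lubotzky and R. J. Zimmer, \emph{Arithmetic structure of fundamental groups and actions of semisimple Lie groups}, Topology 40 (2001), 851--869.

\bibitem[LU69]{LU} R. C. Lyndon and J. L. Ullman, \emph{Groups generated by two parabolic linear fractional transformations}, Canad. J. Math. 21 (1969), 1388--1403.

\bibitem[NB23]{NB} C.-F. Nyberg-Brodda, \emph{On congruence subgroups of $\SL_2(\Z[\frac1p])$ generated by two parabolic elements}, arXiv:2312.11258.

\bibitem[Qui02]{Qui} J.-F. Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002), 563--608.

\bibitem[Sel65]{Sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965), 1--15.

\bibitem[Ser70]{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. (2) 92 (1970), 489--527.

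\bibitem[Sul87]{Sul} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987), 327--351.

\end{thebibliography}
\end{document}
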